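\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fx}{\mathfrak{x}}
\newcommand{\fy}{\mathfrak{y}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\vph}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}
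\title[Endoscopic Cusp Forms]{\bf Endoscopic Cusp Forms on Classical Groups as Global Integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\pi$ be a cuspidal representation of a symplectic or special orthogonal group over a number field. Let $(\tau,b)$ be a block of greatest length in its Arthur parameter, with $\tau$ of even degree and trivial central character. We prove that $\pi$ occurs in the lift of a cuspidal representation of a smaller group, the kernel being a Fourier coefficient of a small representation attached to $\tau$. The group need not be quasi-split, and $\pi$ need not be generic or tempered. For such blocks, this shows that the endoscopy correspondences of Ginzburg and Jiang are exhaustive, and it extends theorems of Kudla--Rallis and M\oe glin from characters to representations of $GL_N$.\\
Keywords: Endoscopy, Fourier coefficients, poles of $L$ functions.\\
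2020 Mathematics Subject Classification. Primary: 11F70, Secondary: 11F30, 11F27.
\end{abstract}
\maketitle
\tableofcontents

\section{\bf Introduction}

A pole of an automorphic $L$ function is expected to signal that the representation comes from a smaller group. For classical groups the trace formula confirms this through identities between characters. It is a different matter to produce the cusp forms themselves from forms on the smaller group. The model for such a result is the theorem of Kudla and Rallis \cite{KR}, extended in \cite{M} and \cite{GJS}: if a twist of the standard $L$ function by a quadratic character has a pole, then the representation occurs in a theta correspondence. Most endoscopic representations are detected only by twists by $GL_N$ with $N>1$, and classical theta series do not reach them.

There is a candidate to replace the theta series. Let $G(V)$ be the symplectic or special orthogonal group of a space $V$, and let $\tau$ be a self-dual automorphic representation of $GL_N$, with $N$ even. Let $U$ be a space of the same kind, of dimension $c=\dim V-Nb$. In a suitable group $G(V')$, with $\dim V'=N(b+c)$, the unipotent orbit $\cO=((N-1)^c\,1^{\dim V})$ has a stabilizer which contains $G(U)\times G(V)$. Take $\Theta$ on $G(V')$ with the Arthur parameter determined by the single block $(\tau,b+c)$. For cuspidal representations $\sigma$ and $\pi$ of the two factors, one can form
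\begin{equation}\label{intro}
\int\limits_{[G(U)]}\int\limits_{[G(V)]}\int\limits_{[U_\cO]}
\Theta(ugh)\,\psi_\cO(u)\,\vph_\sigma(g)\,\vph_\pi(h)\,du\,dh\,dg .
\end{equation}
Integrals of this kind were introduced by Ginzburg in \cite{G1} and \cite{G2}. Jiang \cite{J} formulated them for general Arthur parameters, and proposed a $(\tau,b)$-theory which should extend the results of Kudla and Rallis to them. As recounted in \cite{JZ}, Arthur pointed to this program as a possible answer to Schmid's question of how to pass from endoscopic character identities to modules.

The problem we address is exhaustion. If $(\tau,b)$ occurs in the parameter of $\pi$, is \eqref{intro} nonzero for some $U$, $\Theta$ and cuspidal $\sigma$? We prove in Theorem \ref{main} that it is, provided that $\tau$ has trivial central character and that no block of the parameter is longer than $b$. The representation $\tau$ may be isobaric. In particular, the theorem applies to every endoscopic decomposition of every cuspidal representation with generic parameter of an odd orthogonal group. It also applies to many CAP representations.

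For $b=1$ and globally generic representations of split groups, exhaustion is proved in \cite{G2} by computing Whittaker coefficients. For $N=2$ the integral is the Miyawaki lift of Ikeda \cite{I}, studied further in \cite{At} and \cite{Ito}. Those papers start from $\sigma$ and a holomorphic kernel. The descent constructions of \cite{GRS}, \cite{JZ} and \cite{GS} start from a whole generic parameter. We know of no earlier exhaustion theorem in arbitrary rank for $N>1$ and nongeneric $\pi$.

Our first ingredient is the point of view of Ginzburg and Hundley \cite{GH}. One takes the Fourier coefficient of an Eisenstein series attached to a unipotent orbit, integrates it against a cusp form on the stabilizer, and chooses the orbit by counting dimensions, so that only one double coset survives the unfolding. We apply this to a residue of an Eisenstein series induced from $\pi$ itself, on a much larger group, and to the orbit $((N+1)^c(N-1)^c1^{\dim V})$. The parts $N+1$ strip off everything except $\tau$, and leave the kernel $\Theta$. The parts $N-1$ then give \eqref{intro}. The idea of first climbing to a large group is taken from the work of M\oe glin \cite{M} on theta series, where it is combined with the theory of singular forms \cite{Li}.

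The second ingredient shows that this coefficient is nonzero. We use the raising of orbits of Jiang, Liu and Savin \cite{JLS} and the deformation of Gomez, Gourevitch and Sahi \cite{GGS}, and we follow an exponent through both. After $u$ parts $N+1$ have been produced, the orbit can be raised again unless a certain exponent vanishes, and this exponent turns out to be a nonzero multiple of $c-u$. A single raising step of this shape occurs in \cite{JLXZ} and \cite{Y}. Reading the same deformation backwards proves that $\sigma$ is cuspidal.

The paper is arranged as follows. Section 3 contains the manipulations of Fourier coefficients, and section 4 the definition of the integrals and the main theorem. In section 5 we unfold at the unramified places, and in section 6 we prove cuspidality. The residue is constructed in section 7, and the proof is completed in section 8. Section 9 gives examples. The appendix shows that the kernels are square integrable.

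Some cases remain open. We do not treat $\tau$ of odd degree or with nontrivial central character. We also do not treat blocks which are not of greatest length, for which the relevant pole may be cancelled by a zero of another $L$ function. Finally, the space $U$ and the kernel $\Theta$ are produced by an existence argument, and we do not identify them at the ramified places.

\section{\bf Basic notations}

Let $F$ be a number field, and $\psi$ a nontrivial character of $F\backslash\A$. We write $[G]=G(F)\backslash G(\A)$, and $\cT(G)$ for the smooth functions of uniform moderate growth on $[G]$. Fix a sign $\epsilon$. A \emph{space} is a vector space with a nondegenerate $\epsilon$-symmetric form. We put $G(V)=SO(V)$ if $\epsilon=1$ and $G(V)=Sp(V)$ if $\epsilon=-1$. The split group $SO_2$ is regarded as having no cusp forms, so that all cusp forms on $G(V)$ decrease rapidly. We denote by $S_n$ the irreducible $\mathfrak{sl}_2$-module of dimension $n$, with an invariant form.

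Induction is normalized. For an isotropic flag $X_1\subset X_2\subset\cdots$ in $V$, the modulus character of its stabilizer is
\begin{equation}\label{modulus}
\prod_i|\det{}_{X_i/X_{i-1}}|^{\,\dim V-\dim X_{i-1}-\dim X_i-\epsilon}.
\end{equation}

If $\pi_v$ is unramified, $c_v(\pi)$ is the multiset of eigenvalues of its Satake parameter in the standard representation. Let $T_k^V$ be the spherical Hecke operator of $G(V)(F_v)$ with eigenvalue $p_k(c_v(\pi))$, where $p_k$ is the $k$-th power sum. We also view it in the Bernstein center of the Iwahori block. Since $c_v(\pi)$ is stable under inversion, $T^V_k$ is invariant under $g\mapsto g^{-1}$.

For $\tau$ on a general linear group put
$$c_v(\tau,b)=\{\mu q_v^m\ :\ \mu\in c_v(\tau),\ \ m=\tfrac{1-b}2,\tfrac{3-b}2,\dots,\tfrac{b-1}2\}.$$
A \emph{parameter} is a formal sum $\Psi=\boxplus(\tau_i,b_i)$ of distinct pairs, with each $\tau_i$ unitary, self-dual and cuspidal. It is \emph{generic} if all $b_i=1$. We say that $\pi$ has parameter $\Psi$ if $c_v(\pi)=c_v(\Psi):=\bigsqcup c_v(\tau_i,b_i)$ for almost all $v$. By the endoscopic classification every cuspidal representation has one (\cite{A}, \cite{CZ}, \cite{Is}), but in our theorem this is simply a hypothesis.

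We use the following facts from \cite{JS} and \cite{Sh} about unitary self-dual cuspidal $\rho,\rho'$ on general linear groups. The elements of $c_v(\rho)$ satisfy $q_v^{-1/2}<|\mu|<q_v^{1/2}$. For real $s\ge1$ the function $L^S(s,\rho\times\rho')$ is nonzero, and it is finite except for a simple pole at $s=1$ when $\rho=\rho'$. The partial symmetric and exterior square $L$ functions converge absolutely for $s>1$. An isobaric sum is determined by almost all of its Satake parameters.

The next statement is used only where we say so. See \cite{A} and \cite{S}; its proof there is conditional on the weighted fundamental lemma.
\begin{itemize}
\item[{\bf (W)}] Every cuspidal representation of a group $G(V)$ has an isobaric transfer to the general linear group, compatible with infinitesimal characters and with almost all Satake parameters.
\end{itemize}

Throughout the paper, $\tau=\tau_1\boxplus\dots\boxplus\tau_p$ is a sum of distinct unitary self-dual cuspidal representations, \emph{of even total degree $N=2\ell$ and with trivial central character}. We write $(\tau,b)=\boxplus(\tau_i,b)$. The eigenvalues $1$ and $-1$ have even multiplicity in $c_v(\tau)$. Hence, for almost all $v$, we may fix unramified characters $\chi_1,\dots,\chi_N$ which make up $\tau_v$ and satisfy $\chi_{N+1-i}=\chi_i^{-1}$.

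\section{\bf Operations on Fourier Coefficients}

Let $G$ be reductive, with an invariant form $\la\,,\ra$ on its Lie algebra $\fg$. Let $R=\exp\fr$ be a unipotent subgroup, and let $f\in\fg(F)$ be orthogonal to $[\fr,\fr]$. Put $\psi_f(r)=\psi(\la f,\log r\ra)$ and, for $\vph\in\cT(G)$,
$$\vph^{\fr}(g)=\int\limits_{[R]}\vph(rg)\,\psi_f(r)^{-1}\,dr .$$
Suppose that $f$ belongs to an $\mathfrak{sl}_2$-triple whose semisimple element $h$ satisfies $[h,f]=-2f$, and that $\fr$ is the sum of the $h$-weight spaces of weight at least $2$. Then we write $\cF_f\vph$ for $\vph^\fr$. This is the coefficient attached to the orbit of $f$ in \cite{GH}, section 3.

We need to carry three pieces of data through the standard operations. The first is a semisimple subgroup $H$, possibly trivial, with a rapidly decreasing function $\eta$ on $[H]$. We write
$$\Phi_\eta(g)=\int\limits_{[H]}\Phi(hg)\eta(h)\,dh .$$
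The second is an element $z=z(x)$, where $z(\cdot)$ is a cocharacter commuting with $H$, and $x\in F_v^\times$ has $|x|>1$ for some place $v$. We put $L\Phi(g)=\Phi(zg)$. The third is a polynomial $P$.

Call a smooth function $\Phi$ on $G(\A)$ \emph{negligible} if for each $M$ there is $M'$ such that
$$|D\Phi(z^ng)|\ll_{D,M}|x|^{-nM}\|g\|^{M'}\qquad(n\ge0,\ g\in G(\A))$$
for every right derivative $D$. In the next lemma, $H$ and $z(\cdot)$ are assumed to fix $f$ and to normalize the Lie algebras involved.

\begin{lemma}\label{exchange}
(a) Let $\fd=\fc\oplus\fx\oplus\fy$ be the Lie algebra of a unipotent group, with $[\fd,\fd]\subset\fc$. Suppose that $f$ is orthogonal to $[\fc,\fd]$, $[\fx,\fx]$ and $[\fy,\fy]$, and that $\la f,[\,\cdot,\cdot\,]\ra$ is a perfect pairing on $\fx\times\fy$. Let $d$ be the modulus of $z$ on $(\fc+\fy)/\fc$. Then $P(L)\vph^{\fc+\fy}_\eta=0$ if and only if $P(dL)\vph^{\fc+\fx}_\eta=0$. If $P(dL)\vph^{\fc+\fx}$ is negligible, so is $P(L)\vph^{\fc+\fy}$.

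(b) Let $[\fr',\fr']\subset\fr\subset\fr'$, with $f$ orthogonal to $[\fr',\fr']$. If $P(L)\vph^\fr_\eta=0$, then $P(L)\vph^{\fr'}_\eta=0$. If $z(\cdot)$ has positive weights on $\fr'/\fr$, then $\vph^\fr-\vph^{\fr'}$ is negligible.
\end{lemma}

\begin{proof}
Part (a) is root exchange, as in \cite{GRS}. The Fourier coefficients of $\vph^\fc$ along $\fx$ are the translates of $\vph^{\fc+\fx}$ by $\fy(F)$. Integrating the expansion over $[\fy]$ gives
\begin{equation}\label{exch}
\vph^{\fc+\fy}(g)=\int\limits_{\fy(\A)}\vph^{\fc+\fx}(e^yg)\,\psi_f(e^y)^{-1}dy .
\end{equation}
The same holds with $\fx$ and $\fy$ interchanged. The sum of the absolute values of the Fourier coefficients is bounded by finitely many derivatives of $\vph$. So \eqref{exch} converges absolutely, with a bound polynomial in $\|g\|$. Conjugating $z$ and $H$ past $e^y$ produces the factors $d$ and $1$, and this gives the first assertion.

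For the second, put $\Phi=P(dL)\vph^{\fc+\fx}$. For $a\in\fx(\A)$ we have
$$\Phi(z^ne^ye^ag)=\psi_f(e^a)\psi(\la f,[y,a]\ra)\,\Phi(z^ne^yg).$$
At the finite places this confines $y$ to a compact set of size polynomial in $\|g\|$. At infinity, differentiating in $a$ gains any given power of $\|y\|$, at the cost of a power of $\|g\|$ and of derivatives of $\Phi$. Since $M'$ does not depend on the derivative, the integral of $\Phi$ over $y$ is negligible.

For (b), fix a finite place $w$ and compact open subgroups $K_1\subset K_2\subset\cdots$ exhausting $(\fr'/\fr)(F_w)$. A nontrivial character of $[\fr'/\fr]$ is nontrivial on $K_i$ for large $i$. Hence the average of $\vph^\fr(hz^ne^yg)\psi_f(e^y)^{-1}$ over $y\in K_i$ tends to $\vph^{\fr'}(hz^ng)$, for all $h\in H(\A)$ and all $n$. Dominated convergence gives the first assertion.

The second is the usual approximation by a constant term. The nontrivial characters which occur in the expansion of $\vph^\fr$ at $z^ng$ lie in a lattice. By the product formula, after transport by $z^ng$ their archimedean size is $\gg|x|^{\delta n}\|g\|^{-C}$, for some $\delta,C>0$. Repeated integration by parts gives the bound.
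\end{proof}

Now let $z(\cdot)$ and $H$ commute with a triple containing $h$ and $f$. Let $\fg_{\alpha,\beta}$ be the space of weight $\alpha$ for $h$ and $\beta$ for $z(\cdot)$, and assume that $\fg_{1,0}=0$. Call $t>0$ \emph{critical} if $\alpha+t\beta=1$ for some nonzero $\fg_{\alpha,\beta}$. For noncritical $t$ put
$$\fr_t=\bigoplus_{\alpha+t\beta>1}\fg_{\alpha,\beta},\qquad \vph_t=\vph^{\fr_t},\qquad
\kappa_t=\sum_{\alpha+t\beta>1,\ \beta<0}|\beta|\dim\fg_{\alpha,\beta}.$$
The subscripts $0$ and $\infty$ will refer to small and large $t$. Thus $\vph_\infty$ is the constant term along the parabolic subgroup defined by $z(\cdot)$, followed by $\cF_f$ on its Levi part. The following is the deformation of \cite{GGS}, with the exponents recorded.

\begin{lemma}\label{deform}
(a) If $P(L)(\vph_t)_\eta=0$, then $P(|x|^{-\kappa_t}L)(\vph_\infty)_\eta=0$.

(b) If $P(|x|^{-\kappa_0}L)\vph_\infty=0$, then $P(L)\vph_0$ is negligible.
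\end{lemma}

\begin{proof}
At a critical $t$, let $\fc$ be the part of $\fg$ with $\alpha+t\beta>1$. Let $\fx$ and $\fy$ be the parts with $\alpha+t\beta=1$ and $\beta>0$, respectively $\beta<0$. Crossing $t$ replaces $\fc+\fy$ by $\fc+\fx$. On $\fy$ we have $\alpha>1$, so $\operatorname{ad}f$ is injective there, and the pairing has no kernel in $\fy$. Let $\fx_0$ be its kernel in $\fx$. Pass from $\fc+\fy$ to $\fc+\fx_0+\fy$ by Lemma \ref{exchange}(b), and from there to $\fc+\fx$ by Lemma \ref{exchange}(a). The hypotheses follow from the weights. The product of the factors $d$ over the critical values beyond a given $t$ is $|x|^{-\kappa_t}$.
\end{proof}

We also need to compute a coefficient in two stages. Let $\mathbf U_i=U_i\otimes S_{2\ell_i+1}$ for $i=1,2$, where $\ell_2\le\ell_1$. Let $h_i,f_i$ act through the second factor. Take $G=G(\mathbf U_1\oplus\mathbf U_2\oplus V)$ and $H=G(V)$.

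\begin{lemma}\label{stages}
Suppose that $(\cF_{f_1+f_2}\vph)_\eta\ne0$. Then, for some $g\in G(\A)$, the function $\Theta(g')=\cF_{f_1}\vph(g'g)$ on $[G(\mathbf U_2\oplus V)]$ satisfies $(\cF_{f_2}\Theta)_\eta(1)\neq0$.
\end{lemma}

\begin{proof}
Grade $\fm=\mathbf U_1\otimes\mathbf U_2\subset\fg$ by the weights $(\alpha,\beta)$ of $(h_1/2,h_2/2)$. Let $\fk$ be the sum of the parts of positive weight in $\fg(\mathbf U_1\oplus V)$ and $\fg(\mathbf U_2\oplus V)$. For a set $I$ of weights, let $\fm_I$ be the sum of the corresponding weight spaces. The iterated coefficient is an integral over $\fk+\fm_{\{\alpha>0\}}$, and $\cF_{f_1+f_2}$ is an integral over $\fk+\fm_{\{\alpha+\beta>0\}}$.

For $y=(\alpha_0,\beta_0)$ with $\alpha_0\ge1$ and $-\ell_2\le\beta_0\le-\alpha_0$, put $y^*=(1-\alpha_0,-\beta_0)$. Replace each $y$ by $y^*$, one at a time, in lexicographic order. Since $\ell_2\le\ell_1$, this turns the first set of weights into the second. At the step $y$, the union of the old and the new set is $D=\{\beta\ge\theta(\alpha)\}$, where
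$$\begin{array}{c|ccccc}
\alpha&<1-\alpha_0&1-\alpha_0&1-\alpha_0<\alpha<\alpha_0&\alpha_0&>\alpha_0\\\hline
\theta(\alpha)&+\infty&-\beta_0&1-\alpha&\beta_0&-\infty
\end{array}$$
We check Lemma \ref{exchange}(a) for $\fd=\fk+\fm_D$, $\fc=\fk+\fm_{D\smallsetminus\{y,y^*\}}$, $\fy=\fm_y$ and $\fx=\fm_{y^*}$.

The set $D$ is stable under increasing either coordinate, and $y,y^*$ are minimal in it. It contains $\{\alpha,\beta>0\}$ and misses $\{\alpha,\beta\le0\}$. Hence $[\fk,\fd]$ lies in $\fc$, and it is orthogonal to $f_1+f_2$. The bracket of $\fm_{\alpha,\beta}$ with $\fm_{\alpha',\beta'}$ has a component in $\fg(\mathbf U_2)$ only if $\alpha+\alpha'=0$, and in $D$ this forces $\beta+\beta'\ge2$. It has a component in $\fg(\mathbf U_1)$ only if $\beta+\beta'=0$. In $D$ this forces $\alpha+\alpha'\ge2$, except for the pair $y,y^*$, where the sum is $1$. Finally, $\operatorname{ad}f_1$ maps $\fm_y$ isomorphically onto $\fm_{-y^*}$, so the pairing is perfect.
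\end{proof}

\section{\bf The Global Integrals}

Suppose that $V'$ has dimension $Nj$ and is split over $F_v$. Put
$$I_v(\tau,j)=\Ind\big(\chi_1(\det{}_j)\otimes\dots\otimes\chi_\ell(\det{}_j)\big),$$
induced from the Levi subgroup $GL_j^\ell$ of $G(V')(F_v)$. In the orthogonal case there are two classes of such parabolic subgroups, and we take the sum over both.

\begin{definition}
A {\bf kernel of type} $(\tau,j)$ is a function $\Theta\in\cT(G(V'))$, with $\dim V'=Nj$, such that for almost all $v$ the space $V'$ is split and $\Theta$ generates a subquotient of a finite multiple of $I_v(\tau,j)$.
\end{definition}

A vector in an irreducible square integrable representation with parameter $(\tau,j)$ is such a kernel. (In the symplectic case, add the trivial character to the parameter.) We show in the appendix that under (W) there are essentially no others.

Let $\dim U=c\ge1$ and $\dim V=c+Nb$ with $b\ge1$. Put
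\begin{equation}\label{Vprime}
V'=(U\otimes S_{N-1})\oplus V,
\end{equation}
and let $h,f$ act through $S_{N-1}$. They commute with $G(U)\times G(V)$. For a kernel $\Theta$ of type $(\tau,b+c)$ and a cusp form $\eta$ on $G(V)$, define
\begin{equation}\label{down}
\Theta^*(\eta)(g)=\int\limits_{[G(V)]}\cF_f\Theta(gh)\,\eta(h)\,dh\qquad(g\in G(U)(\A)).
\end{equation}
This function lies in $\cT(G(U))$. Integral \eqref{intro} is the pairing of $\Theta^*(\vph_\pi)$ with $\vph_\sigma$. It converges absolutely, so it is also the pairing of $\vph_\pi$ with the lift of $\vph_\sigma$ to $G(V)$.

\begin{theorem}\label{main}
Let $\pi$ be an irreducible cuspidal representation of $G(V)(\A)$ with parameter $(\tau,b)\boxplus\Psi'$. Assume that every block of $\Psi'$ has length at most $b$, and that $c=\dim V-Nb\ge1$. Then there are a space $U$ of dimension $c$, a kernel $\Theta$ of type $(\tau,b+c)$, and an irreducible cuspidal representation $\sigma$ of $G(U)(\A)$ with parameter $\Psi'$, such that integral \eqref{intro} is nonzero for some $\vph_\sigma$ and $\vph_\pi$.
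\end{theorem}

Here $\pi$ is a given space of cusp forms, and no multiplicity one statement is assumed. Thus no cusp form with this parameter is orthogonal to all the lifts. The proof does not use the trace formula. When $c=0$, the forms in $\pi$ are themselves kernels.

\begin{cor}\label{poles}
Let $\pi$ be irreducible and cuspidal, with a generic parameter, and let $c=\dim V-N\ge1$. Consider the following statements.
\begin{enumerate}
\item $L^S(s,\pi\times\tau_i)$ has a pole at $s=1$ for each $i$.
\item The period \eqref{down} is nonzero on $\pi$, for some $U$ and some kernel of type $(\tau,c+1)$.
\item Integral \eqref{intro} is nonzero, for some $U$, some such kernel, and some cuspidal $\sigma$.
\end{enumerate}
Then $(1)\Rightarrow(2)\Leftrightarrow(3)$. Under (W), all three are equivalent.
\end{cor}

{\bf Remark:} The orbit in \eqref{Vprime} is consistent with the dimension identity of \cite{GH}, in the form used for liftings in \cite{FG}. For example, let $V$ be odd orthogonal and $b=1$. Give $\Theta$ the orbit $(N^{c+1})$, and give $\pi$ and $\sigma$ the regular orbits. Then $\dim\Theta-\dim U_\cO$ and $\dim G(U)+\dim\pi-\dim\sigma$ are both equal to $\frac14(2c^2+2cN+N^2-2c-2N)$.

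\section{\bf Unfolding at the Unramified Places}

In this section we work over $F_v$, with $v$ outside a large finite set.

\subsection{The double cosets}
Suppose that $h$ has even weights on $\fg$, and let $R=\exp\fg_{>0}$. Write $J$ for the exact functor of $(R,\psi_f)$-coinvariants. Let $I$ be parabolically induced from $\xi$. We view it as a space of sections over a variety of flags $E$. We denote by $P_E$ the stabilizer of $E$, by $\fn_E$ the Lie algebra of its unipotent radical, and by $\delta_E$ its modulus character.

Each $R$-orbit of flags contains exactly one \emph{graded} flag, that is, one fixed by $h$. Each orbit of the parabolic subgroup defined by $h$ is fibered in this way over an orbit of its Levi part. By the geometric lemma and localization \cite{BZ}, $J(I)$ has a finite filtration whose quotients are spaces of compactly supported sections of sheaves on the graded flags. The stalk at $E$ is the space of $(R\cap P_E,\psi_f)$-coinvariants of $\xi$, and the map to it is integration over $(R\cap P_E)\backslash R$.

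The tangent space of this quotient is dual to $\fn_{E,<0}$. Hence an element of $P_E$ which commutes with $h$ and $f$ acts on the stalk by $\xi\cdot\nu_E$, where
\begin{equation}\label{nu}
\nu_E=|\det\fn_{E,\ge0}|^{1/2}\,|\det\fn_{E,<0}|^{-1/2}=\delta_E^{-1/2}\,|\det\fn_{E,\geq0}| .
\end{equation}

Suppose that $\xi$ is a character on each general linear factor $GL(E_i/E_{i-1})$. If the stalk is nonzero, then $f$ is orthogonal to the elements of degree $2$ in $\fn_E$ and in these factors. Since $E$ is graded and $f$ has degree $-2$, this says that
\begin{equation}\label{relevant}
fE_i\subset E_{i-1}\quad\text{for all } i .
\end{equation}
We call a graded flag which satisfies \eqref{relevant} \emph{relevant}.

\subsection{A case with one double coset}
Let $\widetilde V=(U^+\otimes S_{N+1})\oplus V'$, where $\dim U^+=c\ge1$ and $\dim V'=Nj$. Let $h,f$ act through $S_{N+1}$.

\begin{lemma}\label{one}
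Let $I$ be induced from $\chi_1(\det_{j+c})\otimes\dots\otimes\chi_\ell(\det_{j+c})\otimes\sigma_0$, where $\sigma_0$ is a smooth representation of the classical factor, which acts on a space of dimension $c$. If $J(I)\neq0$, then $V'$ is split, and $J(I)$ is a multiple of $I_v(\tau,j)$ as a representation of $G(V')$.
\end{lemma}

\begin{proof}
Let $U_1,\dots,U_{N+1}$ be the weight spaces of $U^+\otimes S_{N+1}$, in increasing order. For a relevant flag, $E_i\subset\ker f^i=U_1\oplus\dots\oplus U_i\oplus V'$, and $E_i$ is compatible with this sum for $i\le\ell$. The isotropic space $E_\ell\cap V'$ has dimension at most $\ell j$, while $\dim E_\ell=\ell c+\ell j$. So $E_\ell\cap V'$ is Lagrangian and $E_\ell\supset U_1\oplus\dots\oplus U_\ell$. Applying powers of $f$ gives
$$E_i=U_1\oplus\dots\oplus U_i\oplus E_i',$$
where $E'$ is an isotropic flag in $V'$ with $\dim E'_i=ij$. All such $E'$ occur, so the relevant flags form one orbit under the isometry group of $V'$. The stalk is the space of $\sigma_0$, on which $P_{E'}$ acts by $\nu_E\prod\chi_i(\det)$.

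The parts of $\fn_E$ on which $P_{E'}$ acts nontrivially are $\fn_{E'}$ and the spaces $\Hom(U_a,V')\cap\fn_E$. The latter have targets $E'_1,\dots,E'_\ell$ in degrees $\ge0$, and $E_\ell'^\perp,\dots,E_1'^\perp$ in negative degrees. Since $|\det E_i'|=|\det E_i'^\perp|$, they cancel in \eqref{nu}. Thus $\nu_E=\delta_{E'}^{1/2}$.
\end{proof}

\subsection{The kernel}
We return to the space \eqref{Vprime}.

\begin{lemma}\label{hecke}
For each $k$, the operator $T^V_k-T^U_k-p_k(c_v(\tau,b))$ is nilpotent on the spherical vectors for $G(U)\times G(V)$ in $J(I_v(\tau,b+c))$.
\end{lemma}

\begin{proof}
Extend a flag by $E_{N-i}=E_i^\perp$, so that \eqref{relevant} holds for $1\le i\le N$. Let $U_1,\dots,U_{N-1}$ be the weight spaces of $U\otimes S_{N-1}$ in increasing order, identified with $U$ by means of $f$. The space of weight zero in $V'$ is $U_\ell\oplus V$.

Let $E$ be relevant and $a\neq\ell$. Since $E_i\subset\ker f^i$, we have $E_i\cap U_a=0$ for $i<a$. By duality, $U_a\subset E_i$ for $i>a$. For $i<\ell$ put $X_i=E_{N-i}\cap U_{N-i}$, so that $E_i\cap U_i=X_i^\perp$. For $i<\ell$, the part $Y_i$ of $E_i$ of weight zero lies in $V$. The part $\Lambda$ of $E_\ell$ of weight zero is Lagrangian in $U_\ell\oplus V$, and we put $X_\ell=\Lambda\cap U_\ell$ and $Y_\ell=\Lambda\cap V$.

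Condition \eqref{relevant} now says that $X_1\subset\dots\subset X_\ell$. So a relevant flag amounts to isotropic flags $X$ in $U$ and $Y$ in $V$, together with an isomorphism $X_\ell^\perp/X_\ell\to Y_\ell^\perp/Y_\ell$ with isotropic graph. Put $x_i=\dim X_i$, $y_i=\dim Y_i$ and $r_i=x_i-x_{i-1}$. From $\dim E_i=i(b+c)$ we get $y_i=x_i+ib$. The group $G(U)\times G(V)$ has finitely many orbits on these flags. A stabilizer consists of the pairs in $P_X\times P_Y$ which agree on $U_0=X_\ell^\perp/X_\ell$.

Let $d_i$ and $d_i'$ be the determinants on $X_i/X_{i-1}$ and $Y_i/Y_{i-1}$. The determinant on $E_i/E_{i-1}$ is $d_id_i'$. The space $\fn_{E,\ge0}$ is the sum of the nilradical for the flag $Y_1\subset\dots\subset Y_{\ell-1}\subset\Lambda$ in $\fg(U_\ell\oplus V)$ and of a filtered space with quotients
$$\Hom(U/X_a^\perp,X_a^\perp),\qquad \Hom(U,Y_{a-1}),\qquad\Hom(U/X_a^\perp,Y_a/Y_{a-1})\qquad(1\le a<\ell).$$
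With \eqref{modulus} this gives the following exponents, for $1\le i\le\ell$.
$$\begin{array}{|c|c|c|}\hline
&|d_i|&|d_i'|\\\hline
|\det\fn_{E,\ge0}|&c(\ell+1-i)+b\ell-y_{i-1}-\epsilon&c(\ell+1-i)+b(N-i)-y_{i-1}-\epsilon\\
\delta_E&(b+c)(N+1-2i)-\epsilon&(b+c)(N+1-2i)-\epsilon\\
\delta_X\delta_Y&c-x_{i-1}-x_i-\epsilon&c+Nb-y_{i-1}-y_i-\epsilon\\\hline
\nu_E(\delta_X\delta_Y)^{-1/2}&(r_i+b)/2&r_i/2\\\hline
\end{array}$$
Hence the orbit contributes
$$\Ind_{P_X\times P_Y}\Big(\bigotimes_{i=1}^\ell\chi_i(d_id_i')|d_i|^{(r_i+b)/2}|d'_i|^{r_i/2}\otimes C_c^\infty(G(U_0))\Big).$$
On $G(U)$ the $i$-th character gives the segment $\chi_i|\cdot|^m$ with $\frac{b+1}2\le m\le\frac{b-1}2+r_i$. On $G(V)$ it gives the segment with $\frac{1-b}2\le m\le\frac{b-1}2+r_i$. The left and right actions of $T_k^{U_0}$ on $C_c^\infty(G(U_0))$ agree. So our operator vanishes on each quotient of a finite filtration.
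\end{proof}

\begin{cor}\label{satake}
Let $\eta$ lie in an irreducible cuspidal representation $\pi$, and suppose that $\xi=\Theta^*(\eta)$ is nonzero. Then for almost all $v$ we can write $c_v(\pi)=c_v(\tau,b)\sqcup c_v'$, and $\xi$ is killed by a power of $T_k^U-p_k(c'_v)$ for each $k$. In particular, if \eqref{intro} is nonzero, then $c_v(\sigma)=c_v'$.
\end{cor}

\begin{proof}
The coefficient $\cF_f$ factors through $J$. Moving $T_k^V$ onto $\eta$, we see that $\xi$ is a generalized eigenvector of $T_k^U$ with eigenvalue $p_k(c_v(\pi))-p_k(c_v(\tau,b))$. Every character of the Hecke algebra comes from a Satake parameter, and power sums determine a multiset.
\end{proof}

Cases of this corollary are found in \cite{G1}, \cite{G2}, \cite{I} and \cite{At}.

\section{\bf Cuspidality}

Let $Q$ be the stabilizer of an isotropic subspace of dimension $n$ in $V'$. By the geometric lemma (see \cite{T}), the normalized Jacquet module of $I_v(\tau,j)$ along $Q$ has a finite filtration. On each quotient, $GL_n$ acts by a multiple of a representation induced from the characters
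\begin{equation}\label{jacquet}
\chi_i(\det{}_{n_i})\,|\det{}_{n_i}|^{-(j-n_i)/2}\qquad(1\le i\le N,\quad n_1+\dots+n_N=n).
\end{equation}

\begin{prop}\label{cusp}
Let $\pi$ be irreducible and cuspidal. Suppose that for almost all $v$ the elements of $c_v(\pi)$ have absolute value at most $q_v^{b/2}$. Then $\xi=\Theta^*(\eta)$ is cuspidal, for all $\eta\in\pi$ and all kernels $\Theta$ of type $(\tau,b+c)$.
\end{prop}

\begin{proof}
Assume that $\xi\ne0$. Let $X\subset U$ be isotropic of dimension $k\ge1$, and let $\xi_X$ be the constant term along its stabilizer. Let $z(\cdot)$ have weight $1$ on $X$, weight $-1$ on a dual isotropic space, and weight $0$ on their orthogonal complement. Take a place $v$ outside a large finite set, and $x\in F_v$ with $|x|=q_v$. We find two coprime polynomials in $L$ which kill $\xi_X$.

By Corollary \ref{satake}, $\xi$ generates at $v$ a representation of finite length whose constituents have the cuspidal support given by $c_v'$. On its normalized Jacquet module, an eigenvalue of $z$ is a product of $k$ elements of $c_v'$. Hence $P_1(L)\xi_X=0$, for a polynomial whose roots are nonzero and of absolute value at most $\delta_X(z)^{1/2}|x|^{kb/2}$.

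Next view $z(\cdot)$ in $G(V')$. It defines the parabolic subgroup $Q$ which stabilizes $X\otimes S_{N-1}$. Consider $\Theta_\infty$, and use \eqref{jacquet} with $n=k(N-1)$ and $j=b+c$. The kernel of $f$ on $X\otimes S_{N-1}$ has dimension $k$. By \eqref{relevant}, only the terms with all $n_i\le k$ contribute. Write $n_i=k-k_i$, so that $k_i\ge0$ and $\sum k_i=k$. Since $\prod\chi_i=1$, the function $\Theta_\infty$ is killed by a polynomial in $L$ whose roots have the form
\begin{equation}\label{roots}
\delta_Q(z)^{1/2}\,|x|^{\frac12\left((N-2)k^2+\sum k_i^2-k(N-1)(b+c)\right)}\prod_i\chi_i(x)^{-k_i}.
\end{equation}

The weights of $h$ are even, so $\delta_Q(z)$ is $|x|$ to the power $2\kappa_0+\dim\fg_{0,1}+2\dim\fg_{0,2}$. We have
$$\dim\fg_{0,1}=k\big((N-1)(c-2k)+c+Nb\big),\qquad 2\dim\fg_{0,2}=(N-2)k^2+k(k-\epsilon),$$
and $\delta_X(z)=|x|^{k(c-k-\epsilon)}$. Thus $|x|^{-\kappa_0}$ times \eqref{roots} equals
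\begin{equation}\label{roots2}
\delta_X(z)^{1/2}\,|x|^{\frac12(kb+\sum k_i^2)}\prod_i\chi_i(x)^{-k_i}.
\end{equation}
Since $|\chi_i(x)|<|x|^{1/2}$, this exceeds $\delta_X(z)^{1/2}|x|^{kb/2}$ in absolute value.

By Lemma \ref{deform}(b), $P_2(L)\cF_f\Theta$ is negligible for a polynomial $P_2$ with roots \eqref{roots2}. As $\eta$ decreases rapidly, $P_2(L)\xi$ is negligible. So is $\xi-\xi_X$, by Lemma \ref{exchange}(b). Therefore, for each $g$, the sequence $n\mapsto P_2(L)\xi_X(z^ng)$ decreases faster than any exponential. It also satisfies the recurrence given by $P_1$, and so it is zero. Since $P_1$ and $P_2$ are coprime, $\xi_X=0$. This argument includes the case of an orthogonal hyperbolic plane $U$, where $\xi_X=\xi$.
\end{proof}

\section{\bf A residual representation}

From now on $\pi$ is as in Theorem \ref{main}. Let $V_u$ be the sum of $V$ and $uN$ hyperbolic planes, and put
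$$s_a=a+\tfrac{b+1}2\qquad(0\le a<c).$$
Let $Q_0$ be the parabolic subgroup of $G(V_c)$ with Levi part $GL_N^c\times G(V)$. We realize $\tau$ by Eisenstein series on $GL_N$. This realization is globally generic \cite{Sh}. For the general theory of Eisenstein series we refer to \cite{MW2}.

\begin{lemma}\label{nopole}
The global intertwining operator for $\tau_i|\det|^s\otimes\pi$ is holomorphic for real $s\ge(b+3)/2$.
\end{lemma}

\begin{proof}
We use the unitarity argument of Kim \cite{K}. A pole would give a square integrable residue. So for almost all $v$, the representation $I(s)=\Ind(\tau_{i,v}|\det|^s\otimes\pi_v)$ would have a unitary quotient. For $s\ge(b+3)/2$ the exponents of $\tau_{i,v}|\det|^s$ exceed $1+b/2$, while those of $\pi_v$ are less than $b/2$ in absolute value. Hence every rank one factor of the local intertwining operator is invertible. Also $I(s)$ is a quotient of a standard module, and the image of the operator is its Langlands quotient. Thus $I(s)$ is irreducible on the whole half line. If it were unitary at one point, it would remain so as $s\to\infty$, by continuity of the Hermitian form. This is impossible, because the Hecke eigenvalues of unitary representations are bounded.
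\end{proof}

\begin{prop}\label{tower}
There is a square integrable automorphic form $\cE$ on $G(V_c)$ with the following properties.

(a) At almost all $v$ it generates an irreducible unramified representation with Satake parameter $c_v(\tau,b+2c)\sqcup c_v(\Psi')$.

(b) The component of its constant term along $Q_0$ with normalized central exponent $(-s_{c-1},\dots,-s_0)$ is a nonzero element of
$\Ind_{Q_0}(\tau|\det|^{-s_{c-1}}\otimes\dots\otimes\tau|\det|^{-s_0}\otimes\pi)$.
\end{prop}

\begin{proof}
Form the Eisenstein series $E(\phi,\zeta)$ from the cuspidal data $\bigotimes_{a,i}\tau_i|\det|^{\zeta_{a,i}}\otimes\pi$, with $a$ in decreasing order. The point $\zeta^0$ given by $\zeta_{a,i}=s_a$ lies in the closed positive chamber. The operator $M(w,\zeta)$ is a product of rank one operators, one for each reduced positive root which $w$ makes negative. These are holomorphic at zero and have at most simple poles at positive arguments. By \cite{MW1}, those of general linear type have a pole only for equal representations and the argument $1$.

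Together with Lemma \ref{nopole}, this shows that the only singular hyperplanes through $\zeta^0$ are given by the $cp$ factors of
$$D(\zeta)=\prod_i(\zeta_{0,i}-s_0)\prod_{a\ge1,\,i}(\zeta_{a,i}-\zeta_{a-1,i}-1).$$
Thus every $D(\zeta)M(w,\zeta)$ is holomorphic at $\zeta^0$, and so is $D(\zeta)E(\phi,\zeta)$. Let $\cE$ be its value there.

A Weyl element $w$ contributes to the constant terms of $\cE$ only if it makes all the $cp$ corresponding roots negative. These roots form a basis, in which $\zeta^0$ has strictly positive coordinates. So $w\zeta^0$ is a strictly negative combination of the simple roots, and $\cE$ is square integrable by Langlands' criterion. It is a spherical Hecke eigenvector in a unitary representation at almost all places, which gives (a).

Let $w_1$ be the element which makes negative exactly the roots in the radical of $Q_0$. Restrict to the line $\zeta_{a,i}=s_a+(a+1)t$, on which $D$ vanishes to order $cp$. The operator $M(w_1,\zeta)$ is the product of the local operators at $v\in S$ and of the Gindikin--Karpelevich factor. No local operator vanishes identically at $t=0$. Indeed, on a suitable smooth section supported in the open cell for $Q_0$, its value at the identity is nonzero and independent of $t$. By density, the order at $t=0$ is the same on $K$-finite sections.

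The Gindikin--Karpelevich factor is a product of quotients $L^S(s)/L^S(s+1)$, whose numerators are
$$L^S(\zeta_{a,i}-\zeta_{a',i'},\tau_i\times\tau_{i'})\ \ (a>a'),\qquad L^S(\zeta_{a,i}+\zeta_{a',i'},\tau_i\times\tau_{i'}),\qquad L^S(\zeta_{a,i},\tau_i\times\pi),$$
and symmetric or exterior squares at $2\zeta_{a,i}$. All blocks of the parameter of $\pi$ have length at most $b$. So $L^S(s_a,\tau_i\times\pi)$ is a product of Rankin--Selberg $L$ functions at real points $\ge1$. It has a simple pole if $a=0$, and is finite and nonzero otherwise. The first family gives $(c-1)p$ simple poles. All other numerators, and all denominators, are finite and nonzero. Hence $M(w_1,\zeta)$ has a pole of order $cp$, and we may choose $\phi$ such that $\phi_1=(DM(w_1))(\zeta^0)\phi$ is nonzero.

The coordinates of $w\zeta^0$ are those of $\zeta^0$, up to order and sign. If their averages over the successive factors $GL_N$ are $-s_{c-1},\dots,-s_0$, then they are constant on each factor. So $w$ differs from $w_1$ by a Weyl element of $GL_N^c$, whose intertwining operator is evaluated on the unitary axis. The component in (b) therefore has the same cuspidal constant terms as the unitary Eisenstein series on $GL_N^c$ formed from $\phi_1$. The two are equal, and nonzero.
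\end{proof}

\section{\bf Raising the orbit with a theta function}

\subsection{One step}
Suppose that we are given a decomposition
\begin{equation}\label{Vu}
V_u=(U^+\otimes S_{N+1})\oplus(U\otimes S_{N-1})\oplus V,\qquad\dim U^+=\dim U=u .
\end{equation}
Let $B$ be a space of the least positive dimension $\lambda$. Thus $\lambda=1$ in the orthogonal case and $\lambda=2$ in the symplectic case. Put $A=S_N\otimes B$. The space $A\otimes S_2$ is hyperbolic, so we may write
$$V_{u+\lambda}=(A\otimes S_2)\oplus V_u .$$
Let $h,f$ act through $S_N$ and through \eqref{Vu}. A second $SL_2$ acts through $S_2$. Denote its diagonal cocharacter by $z(\cdot)$ and its root vectors by $e'$ and $f'$. The parabolic subgroup $Q$ defined by $z(\cdot)$ has Levi part $GL(A)\times G(V_u)$. In $\fg_{\alpha,\beta}$ we have $|\beta|\le2$ and $\alpha\equiv\beta\pmod2$.

We have $S_N\otimes S_2=S_{N+1}\oplus S_{N-1}$. So for $a\in F^\times$, the element $f+af'$ defines a decomposition \eqref{Vu} with $u+\lambda$ in place of $u$.

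\begin{prop}\label{raise}
Let $\vph\in\cT(G(V_{u+\lambda}))$, and let $\eta$ be a cusp form on $H=G(V)$. Suppose that $(\cF_{f+af'}\vph)_\eta=0$ for all $a\in F^\times$. Then, for positive real $x$ at an archimedean place,
$$(\vph_\infty)_\eta(z(x)g)=\delta_Q(z(x))^{1/2}|x|^{-\gamma}(\vph_\infty)_\eta(g),\qquad
\gamma=\tfrac\lambda2\big((2N-1)u+c+Nb+N\lambda\big).$$
\end{prop}

\begin{proof}
We have $\fr_0=\fg_{\ge2}\oplus\fg_{1,1}$. For $a\in F$, let $\vph^{(a)}$ be the coefficient along $\fr_0\oplus Fe'$ with the character $\psi_{f+af'}$. The kernel of $\operatorname{ad}f$ on $\fg_{0,2}$ is $Fe'$. Hence Lemma \ref{exchange}(a) exchanges $\fg_{2,-2}$ with $\fg_{0,2}/Fe'$. For $a\neq0$ the result is $\cF_{f+af'}\vph$, and for $a=0$ it is $\vph_t$ with $\frac12<t<1$. In particular $\vph^{(a)}_\eta=0$ for $a\ne0$.

Put $\fx=\fg_{1,-1}$ and $m=\dim\fx$. The group $R_1=\exp\fg_{\ge1}$ maps onto the Heisenberg group of $\fx\oplus\fg_{1,1}$. Realize the Weil representation $\omega$ with central character $\psi_f$ on the Schwartz space of $\fx(\A)$. The group $H$ preserves the polarization, acts by linear substitutions, and commutes with the metaplectic group $\widetilde{SL}_2(\A)$. As in \cite{JLS}, form the Fourier--Jacobi coefficient, and integrate it against $\eta$:
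$$\mathcal J(g')=\int\limits_{[H]}\int\limits_{[R_1]}\vph(rhg'g)\,\overline{\theta_\phi(rhg')}\,\eta(h)\,dr\,dh\qquad(g'\in\widetilde{SL}_2(\A)).$$
Unfolding the theta series shows that the Fourier coefficients of $\mathcal J$ along $\exp(\A e')$ are
\begin{equation}\label{FJ}
\int\limits_{\fx(\A)}\vph^{(a)}_\eta(e^yg'g)\,\overline{\omega(g')\phi(y)}\,dy\qquad(a\in F).
\end{equation}
Only $a=0$ survives. So $\mathcal J$ is left invariant under $\exp(\A e')$ as well as $SL_2(F)$. It is therefore constant, and equal to \eqref{FJ} with $a=0$.

We have $\omega(z(x))\phi(y)=|x|^{m/2}\phi(xy)$. Comparing $g'=z(x)$ with $g'=1$, for all $\phi$, gives
$$\vph^{(0)}_\eta(z(x)g)=|x|^{m/2}\vph^{(0)}_\eta(g).$$
By the exchange above and Lemma \ref{deform}(a), $(\vph_\infty)_\eta$ transforms by $|x|^{m/2+\kappa_0}$. On the other hand $\delta_Q(z(x))^{1/2}=|x|^{\kappa_0+m+\dim\fg_{0,2}}$. Hence $\gamma=m/2+\dim\fg_{0,2}$.

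For odd $n$, the space of weight one in $S_N\otimes S_n$ has dimension $\min(N,n)$. Therefore $m=\lambda(uN+u(N-1)+c+Nb)$. The space $\fg_{0,2}$ is the part of weight zero in $\wedge^2A$ or $\operatorname{Sym}^2A$, and has dimension $N\lambda^2/2$. This gives the value of $\gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\cE$ be as in Proposition \ref{tower}. For $0\le u\le c$ we define a set $\mathcal R_u\subset\cT(G(V_u))$. Start from a right translate of $\cE$, and take its constant term along the parabolic subgroup with Levi part $GL_N^{c-u}\times G(V_u)$. Project to the generalized central exponent $(-s_{c-1},\dots,-s_u)$. Then take a Whittaker coefficient on each $GL_N$, and restrict to $G(V_u)$. Thus $\mathcal R_c$ consists of the translates of $\cE$. By Proposition \ref{tower}(b), $\mathcal R_0$ contains a nonzero vector of $\pi$. Let $\eta$ be its complex conjugate.

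We claim that for $u=0,\lambda,2\lambda,\dots,c$ there are a decomposition \eqref{Vu}, with nilpotent element $f_u$, and a function $\vph\in\mathcal R_u$, such that $(\cF_{f_u}\vph)_\eta\neq0$. This is clear for $u=0$.

Assume it for some $u<c$. The constant term along $Q$ of a function $\vph\in\mathcal R_{u+\lambda}$ is finite under $z(x)$. Consider its component of normalized exponent
$$-N(s_u+\dots+s_{u+\lambda-1})=-\tfrac\lambda2\big(2Nu+Nb+N\lambda\big)=-\gamma+\tfrac\lambda2(c-u).$$
Apply $\cF_{f_u}$ to this component, and pair it with $\eta$. By induction, for some $\vph$ the resulting function on $GL(A)$ has a nonzero constant term along $GL_N^\lambda$, with a nonzero Whittaker coefficient. Its coefficient attached to the orbit $(N^\lambda)$ is then nonzero. For $\lambda=1$ this is the same statement. For $\lambda=2$ it follows from Lemma \ref{deform}(a) for the group $GL(A)$, with $P=1$ and a cocharacter which scales one copy of $S_N$.

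Thus $(\vph_\infty)_\eta$ has a nonzero component of exponent $-\gamma+\frac\lambda2(c-u)$, and this is not $-\gamma$. By Proposition \ref{raise}, $(\cF_{f+af'}\vph)_\eta\ne0$ for some $a\neq0$. The claim follows.

Now take $u=c$, and apply Lemma \ref{stages} with $\mathbf U_1=U^+\otimes S_{N+1}$ and $\mathbf U_2=U\otimes S_{N-1}$. We obtain a function $\Theta(g')=\cF_{f_1}\cE(g'g)$ in $\cT(G(V'))$, with $V'$ as in \eqref{Vprime}, such that $\Theta^*(\eta)\ne0$.

By Proposition \ref{tower}(a), at almost all $v$ the form $\cE$ generates the unramified subquotient of a representation $I$ as in Lemma \ref{one}, with $j=b+c$. Here $\sigma_0$ is a suitable unramified representation with Satake parameter $c_v(\Psi')$. Since $J$ is exact, $\Theta$ generates a subquotient of a multiple of $I_v(\tau,b+c)$. A finite multiple suffices, because the representation has one generator. So $\Theta$ is a kernel of type $(\tau,b+c)$.

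The elements of $c_v(\pi)$ have absolute value less than $q_v^{b/2}$. By Proposition \ref{cusp}, $\Theta^*(\eta)$ is cuspidal. It is nonzero, so it pairs nontrivially with some irreducible cuspidal $\sigma$. By Corollary \ref{satake}, $\sigma$ has parameter $\Psi'$. This proves the theorem for $\bar\pi$. Since $\pi$ and $\bar\pi$ have the same parameter, we may interchange them. \qed

\subsection{Proof of Corollary \ref{poles}}
Statement (1) says that each $\tau_i$ occurs in the parameter of $\pi$. So (1) implies (3), by Theorem \ref{main}. Clearly (3) implies (2), and the converse follows from Proposition \ref{cusp} with $b=1$. Assume (3) and (W). By Corollary \ref{satake}, the parameter of $\pi$ and the sum of $\tau$ with the transfer of $\sigma$ agree at almost all places. So they are equal, which gives (1). \qed

\section{\bf Some Examples}

\subsection{Odd orthogonal groups}
Let $V$ be any quadratic space of odd dimension, and let $\pi$ have a generic parameter $\rho_1\boxplus\dots\boxplus\rho_n$, with each $\rho_i$ of symplectic type. Every partial sum has even degree and trivial central character. So Corollary \ref{poles} applies to every endoscopic decomposition of the parameter. Removing one summand at a time joins $\pi$ to the trivial representation of $SO_1$ by a chain of $n$ nonzero integrals \eqref{intro}, in which all the intermediate representations are cuspidal.

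The last link of this chain shows why the kernel must be allowed to vary. There $c=1$, and $V'$ is Witt equivalent to the sum of $V$ and a line. If $V$ is not split, then neither is $V'$. So the residue on the split group, which suffices for generic representations, cannot serve.

\subsection{The case $N=2$}
Let $\tau$ be cuspidal on $PGL_2$. Then $V'=U\oplus V$, and the kernel is simply restricted to $G(U)\times G(V)$. In the symplectic case it has the Satake parameters of an Ikeda lift of $\tau$. Theorem \ref{main} is then a converse to the theorem of Ikeda \cite{I}. Every cuspidal representation of a symplectic group which has $(\tau,b)$ as a longest block occurs in the Miyawaki lift of a cusp form, for some kernel nearly equivalent to the Ikeda lift.

For an orthogonal example, let $\dim V=5$ and let $\pi$ have parameter $\tau\boxplus\tau'$. Then $c=3$, and $\cE$ is a residue on $SO_{17}$ with parameter $(\tau,7)\boxplus\tau'$. Three raising steps lead to the orbit $(3^31^8)$. The corresponding coefficient is a kernel of type $(\tau,4)$ on $SO_8$, and it joins $\pi$ to a representation of $SO_3$ with parameter $\tau'$.

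\section{\bf Appendix}

In \cite{J} the kernel is taken from the discrete spectrum. We show here that, granting (W), this can be arranged in Theorem \ref{main} and Corollary \ref{poles}. The projections of a kernel to the $K_\infty$-types are again kernels, and their sum converges to it in $\cT(G(V'))$. So it is enough to prove the following.

\begin{prop}
Assume (W). A $K_\infty$-finite kernel $\Theta$ of type $(\tau,j)$, with $j\ge2$, is a square integrable automorphic form. Hence it is a finite sum of kernels which lie in irreducible square integrable representations.
\end{prop}

\begin{proof}
Let $P$ be a parabolic subgroup with Levi part $M$, and let $A_M$ be the usual central real vector group. Project the constant term of $\Theta$ along $P$ to a cuspidal representation $\rho$ of $M(\A)/A_M$. This gives functions on $A_M$. Fix two places of different residue characteristic at which $\Theta$ generates representations of finite length. At each of them, the center of $M$ acts on the Jacquet module through a finite dimensional algebra. The two centers give a dense group of translations of $A_M$. So our functions are exponential polynomials, of degree bounded independently of $\rho$.

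For each exponent $\mu$ which occurs, $\rho_\mu$ is a subquotient of the Jacquet module of $I_v(\tau,j)$ at almost all places. By (W) and \cite{JS}, the transfer of $\Ind\rho_\mu$ is the isobaric sum attached to $(\tau,j)$, with the trivial character added in the symplectic case. So its infinitesimal character lies in a fixed finite set. Therefore an ideal of finite codimension in the center of the enveloping algebra kills all the cuspidal components of $\Theta$. It then kills $\Theta$, and $\Theta$ is an automorphic form.

Now let $P$ stabilize an isotropic subspace of dimension $n>0$. The part of $\rho_\mu$ in $GL_n$ has the form $\boxplus_m\tau^{(m)}|\det|^m$, where $m=\frac{1-j}2,\dots,\frac{j-1}2$ and each $\tau^{(m)}$ is a partial sum of $\tau$. By \eqref{jacquet}, its Satake parameter is a union of segments $\chi_i|\cdot|^m$ which begin at $m=\frac{1-j}2$. The exponents of the $\chi_i$ differ by less than $1$, so $c_v(\tau^{(m+1)})\subset c_v(\tau^{(m)})$. Hence the degrees of the $\tau^{(m)}$ do not increase with $m$.

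If these degrees were constant, all the $\tau^{(m)}$ would be equal. Then some $\tau_i|\det|^{(j-1)/2}$ would occur twice in the transfer, once from $GL_n$ and once from its dual, which is impossible. Therefore $\sum_m m\deg\tau^{(m)}<0$. This is Langlands' criterion for square integrability.
\end{proof}

\end{document}
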